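# Plateau's problem for size: existence in ℝ³, and a rectifiable curve with no minimizer

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every smooth closed curve in ℝ³ bounds an integral current of least size. The same holds for every integral cycle of bounded multiplicity on an Ahlfors-regular curve. Finite length is not enough: some rectifiable Jordan curve in ℝ³ bounds no size-minimizing integral current. Integral boundaries with no minimizer exist in all dimensions 2 ≤ d < n.

## 1. Introduction

All integral currents in this paper have compact support. A *filling* of an integral (d−1)-cycle Γ in ℝⁿ is an integral current T with ∂T = Γ. If T has multiplicity θ ≥ 1 on the rectifiable set set(T), put

$$\mathbf M(T)=\int_{\mathrm{set}(T)}\theta\,d\mathcal H^d,\qquad \mathbf S(T)=\mathcal H^d(\mathrm{set}(T)),\qquad \sigma(\Gamma)=\inf_{\partial T=\Gamma}\mathbf S(T).$$

Plateau's problem for size asks whether σ(Γ) is attained. Minimizers of the size **S**, unlike those of the mass **M**, can have the triple junctions seen in soap films. The difficulty is that size does not control mass, so the Federer–Fleming compactness theorem does not apply.

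The same difficulty motivates the work of Ambrosio and Ghiraldin [2, 3]. They recover compactness by admitting flat chains and Jacobians of finite size and possibly infinite mass. We study when the solution of such an enlarged problem has finite mass after all.

### Previous results

- Morgan [17] proved existence in codimension one for smooth boundaries lying on the boundary of a convex body. He also observed that minimizing sequences can have unbounded mass.
- De Pauw and Hardt [12] solved approximating problems with integrand θ^α, 0 < α < 1, in a generalized class.
- Reifenberg's problem for compact sets has solutions with integer coefficients, and for smooth curves its infimum equals σ(Γ) (De Pauw [11], Fang [13], Fang–Feuvrier–Liu [14]). It was not known whether a minimizing set carries a filling.
- Brakke's covering-space model [6] has minimizers for infinite normal covers (Tissot [19]). Similarly, jump-minimizing liftings of circle-valued maps exist in GSBV, but in general not in SBV (Bellettini–Marziani–Scala [5]). These results do not bound the mass.

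Existence has remained open even for a smooth closed curve in ℝ³; see David [7, §2.c] and [8].

### New results

**Theorem 1.** *Let K ⊂ ℝ³ be compact and connected, with ℋ¹(K ∩ B_r(x)) ≤ Λr for all x and r. Let Γ be an integral 1-cycle with ‖Γ‖ ≤ Λℋ¹⌞K. Then Γ has a filling T with*

$$\mathbf S(T)=\sigma(\Gamma),\qquad \mathbf M(T)\le C(\Lambda)(\operatorname{diam}K)^2.$$

This covers every finite sum of smoothly immersed, polygonal or chord-arc closed curves: join them by segments to obtain K. The curves may be knotted or linked, and may intersect.

The upper density bound cannot be replaced by finite length.

**Theorem 2.**

*(a) There is a rectifiable Jordan curve in ℝ³, locally polygonal away from one point, that has no size-minimizing filling.*

*(b) Whenever 2 ≤ d < n, there is an integral (d−1)-cycle in ℝⁿ that has no size-minimizing filling.*

*In both cases the masses tend to infinity along every size-minimizing sequence.*

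Theorem 1 follows from an estimate for hypersurfaces in every dimension (Theorem 4): the multiplicity of a generalized minimizer lies in L^{1/(n−2)}. This gives finite mass when n = 3. We do not settle existence for smooth boundaries in ℝⁿ when n ≥ 4.

### Method

Take n = 3, and let a_k be the area on which a generalized minimizer has multiplicity k. Reduction modulo k erases this area, and a good choice of the resulting cut gives a_k ≤ C/k². Separately, we test stationarity with the Riesz transform of the boundary and obtain Σ√a_k ≤ C. Together these give Σka_k ≤ CΣ√a_k < ∞.

**Notation.** From now on n ≥ 3 and ℋ = ℋ^{n−1}. By the Hodge star, we identify (n−1)-currents of finite mass with vector measures. The boundary operator becomes the curl. Two fillings of the same (n−2)-cycle then differ by Du, where u ∈ BV(ℝⁿ; ℤ) has compact support.

## 2. Minimal partitions

A *partition* of an open set V is a measurable function w: V → ℤ whose *phases* {w = i} have locally finite total perimeter. Its jump set J_w is the union of their reduced boundaries, with unit normal ν. We use the following facts from [4, §4.4].

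- The total perimeter is 2ℋ(J_w).
- ℋ-almost every point is either a density point of one phase or lies in the reduced boundary of exactly two.
- On a ball, a sequence with bounded ℋ(J_w) has a subsequence that converges in measure to a partition, after injective relabelling of the values.

Call w *minimal* if no compactly supported modification decreases the area of J_w. The following lemma is essentially classical; see Massari–Tamanini [16]. We include a proof because we need uniform constants.

**Lemma 3.** *Let w be minimal in V, and let B_r ⊂ V be a ball.*

*(a) ℋ(J_w ∩ B_r) ≤ Cr^{n−1}, and J_w is a stationary varifold in V.*

*(b) After relabelling, a sequence of minimal partitions of a ball, or of balls increasing to ℝⁿ, subconverges locally in measure to a minimal partition.*

*(c) For each N there is ε_N > 0 with the following property. If F ⊂ ℤ has at most N elements and |{w ∉ F} ∩ B_r| ≤ ε_N rⁿ, then w ∈ F a.e. in B_{r/2}.*

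*(d) Up to a null set, w takes at most N₀(n) values in B_{r/2}.*

*Proof.* (a) For the first claim, replace w by a constant in a ball. For the second, compose w with compactly supported flows.

(b) Convergence w_j → w follows from (a). Given a competitor for w, use it inside a suitable ball B_t, and use w_j outside. The gluing costs ℋ(∂B_t ∩ {w_j ≠ w}), which tends to zero along a subsequence for a.e. t. Lower semicontinuity of perimeter gives minimality.

(c) Put A = {w ∉ F} and m(s) = |A ∩ B_s|. Replace w on A ∩ B_s by a value i ∈ F. For a.e. s, minimality shows that the interface between A and {w = i} in B_s has area at most m′(s). Summing over i bounds the perimeter of A ∩ B_s by (N+1)m′(s). The isoperimetric inequality gives m′ ≥ c_N m^{1−1/n}. Hence m(r/2) > 0 implies m(r) ≥ c′_N rⁿ.

(d) We first record an observation. Suppose w_j → w as in (b), continuous vector fields Y_j converge locally uniformly to Y, and $\int_{J_{w_j}}(Y_j\cdot\nu)^2\,d\mathcal H\to0$ locally. By weak convergence of derivatives and Cauchy–Schwarz,

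$$Y\cdot D\mathbf 1_P=0\quad\text{for every phase }P\text{ of }w.\tag{1}$$

The monotonicity formula [18, §17] and (1), with Y(y) = y, show that every blow-up of a minimal partition is conical.

We claim that a conical minimal partition of ℝⁿ has finitely many phases. Use downward induction on the dimension of a subspace L of translations preserving it. If dim L ≥ n−1, there are at most two phases. Otherwise, a blow-up at x ∉ L is invariant under L + ℝx, again by (1). By induction it has finitely many phases. By (c), finitely many phases of the cone occur near x. Compactness of the unit sphere of L^⊥ proves the claim.

By (c), every minimal partition is therefore locally finite. If no uniform N₀ existed, take minimal partitions of B₁ with more and more phases in B_{1/2}. A limit given by (b) has finitely many phases in B_{3/4}. Applying (c) on finitely many balls gives a contradiction. ∎

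## 3. Liftings

In Sections 3 and 4, K ⊂ ℝⁿ is a compact, uniformly rectifiable set of dimension n−2. We normalize so that 0 ∈ K and diam K = 1, and put μ = ℋ^{n−2}⌞K. We use only the following properties of such sets, for which see David–Semmes [9].

**(K1) Ahlfors regularity.** For x ∈ K and 0 < r ≤ 1, we have C⁻¹r^{n−2} ≤ μ(B_r(x)) ≤ Cr^{n−2}.

**(K2) Bounded Riesz transforms.** The functions

$$R_r(z)=\int_{|z-x|>r}\frac{z-x}{|z-x|^{n-1}}\,d\mu(x)$$

are bounded in L²(μ), uniformly in r > 0.

**(K3) Bilateral weak geometric lemma.** Call (x,r) *ε-flat* if there is an (n−2)-plane L such that K ∩ B_r(x) lies within εr of L, and L ∩ B_r(x) lies within εr of K. For each ε > 0, the pairs in K × (0,1) that are not ε-flat have measure at most C(ε) with respect to dμ dr/r.

The set K in Theorem 1 is uniformly rectifiable, with constants depending only on Λ [9].

Let Γ be an integral (n−2)-cycle with ‖Γ‖ ≤ Λμ. Constants below depend only on n, Λ and the constants in (K1)–(K3). Put Ω = ℝⁿ∖K and δ(y) = dist(y,K).

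### 3.1. A circle-valued map

We first realize Γ as the Jacobian of a circle-valued map. The construction is standard; compare [1].

Let T₀ be the cone over Γ with vertex 0, and let Φ be the fundamental solution of the Laplacian. The function f = div(Φ∗T₀) satisfies

$$\partial_jf-(T_0)_j=\sum_i\partial_i\Phi*\big(\partial_j(T_0)_i-\partial_i(T_0)_j\big).$$

The right side is a locally integrable function, smooth in Ω. By (K1) it is bounded by $C\int|y-x|^{1-n}d\mu(x)\le C/\delta(y)$. Multiply f by a cutoff that equals 1 on B₂ and is supported in B₃. We obtain φ₀ ∈ BV(ℝⁿ) with

$$D\varphi_0=h\,dy+T_0,\qquad h\in C^\infty(\Omega;\mathbb R^n),\quad \operatorname{spt}h\subset B_3,\quad |h|\le C/\delta.\tag{2}$$

On a ball V ⋐ Ω we have curl h = 0, so h = ∇ψ for a smooth ψ. Since T₀ has integer multiplicity, the BV chain rule shows that exp(2πi(φ₀−ψ)) is constant on V. We always normalize ψ so that φ₀−ψ is integer-valued. In particular, U = exp(2πiφ₀) is smooth in Ω.

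A *lifting* is a measurable function φ: ℝⁿ → ℝ, constant outside a bounded set, such that w = φ−ψ is a partition of every such ball V. The local jump sets define a set J_φ ⊂ Ω, with multiplicity θ_φ = |w⁺−w⁻|. Put

$$E(\varphi)=\mathcal H(J_\varphi).$$

Every filling T = T₀+Du gives a lifting φ₀+u with E(φ₀+u) = **S**(T). Conversely,

$$\int_{J_\varphi}\theta_\varphi\,d\mathcal H<\infty\quad\Longrightarrow\quad T=D\varphi-h\,dy\ \text{ is a filling, with }\ \mathbf S(T)=E(\varphi),\ \ \mathbf M(T)=\int_{J_\varphi}\theta_\varphi\,d\mathcal H.\tag{3}$$

Indeed, the truncations of φ have variation in Ω at most ∫|h| + ∫θ_φ. They are bounded and ℋ(K) = 0, so the same bound holds in ℝⁿ. Since φ is constant near infinity, the Sobolev inequality gives φ ∈ BV_loc(ℝⁿ). The measure T does not charge K, and locally in Ω it equals Dw. Finally, T−T₀ = D(φ−φ₀) has no boundary.

**Theorem 4.** *There is a lifting φ that minimizes E. It satisfies E(φ) = σ(Γ) and*

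$$\int_{J_\varphi}\theta_\varphi^{1/(n-2)}\,d\mathcal H\le C.$$

For n = 3, this and (3) prove Theorem 1, after rescaling.

### 3.2. Reduction modulo k

The next lemma averages over the position of a cut, a device familiar from the lifting theorem of Dávila and Ignat [10]. It will be essential that we may restrict the cut to a chosen set of values.

**Lemma 5.** *Let φ be a lifting with E(φ) < ∞, and let k ≥ 1 be an integer. Let G ⊂ ℝ be a k-periodic Borel set with |G ∩ [0,k)| ≥ k/2. Then*

$$\sigma(\Gamma)\le E(\varphi)-\mathcal H(\{\theta_\varphi=k\})+\frac2k\int_{\{\varphi\in G\}}|h|\,dy.$$

*Proof.* For a.e. t, the set Σ_t = {U = e^{2πit}} is a smooth hypersurface in Ω, and ℋ(Σ_t ∩ J_φ) = 0. For such t, put

$$\varphi^t=\varphi-k\left\lfloor\frac{\varphi-t}{k}\right\rfloor\in[t,t+k).$$

Locally, φᵗ−ψ is an integer-valued function of the two partitions w and ⌊ψ−t⌋. Thus φᵗ is a lifting.

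The jumps of φ of height k disappear in φᵗ. Up to an ℋ-null set, new jumps occur only on

$$C_t=\{y\in\Omega:\ y\text{ is a density point of a local phase, and }\tilde\varphi(y)\in t+k\mathbb Z\},$$

where $\tilde\varphi$ is the approximate limit. The coarea formula, applied to ψ on each phase, gives

$$\int_{G\cap[0,k)}\mathcal H(C_t)\,dt=\int_{\{\varphi\in G\}}|h|\,dy.$$

Choose t ∈ G for which ℋ(C_t) is at most its average. Then E(φᵗ) is at most the right side of the asserted inequality. All jumps of φᵗ have height at most k, so (3) turns φᵗ into a filling. ∎

Taking G = ℝ and k → ∞ shows that

$$\inf E=\sigma(\Gamma).\tag{4}$$

### 3.3. A minimizing lifting

This step is a concentration-compactness argument of the kind used in [5, 19].

Take fillings T_j = T₀+Du_j with **S**(T_j) → σ(Γ). By projection, we may assume they are supported in $\overline B_1$. The areas ℋ(J_{u_j}) are bounded. After passing to a subsequence, there are disjoint sets P_i covering almost all of B₄, and integers c_{ij}, such that u_j−c_{ij} → 0 in measure on P_i. By a diagonal argument, we may assume that each difference c_{ij}−c_{i′j} is either eventually constant or divergent in absolute value.

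Group together the P_i for which these differences are eventually constant. We obtain sets A_α, integers c_j^α and an integer-valued function u such that

$$u_j-c_j^\alpha\to u\ \text{ in measure on }A_\alpha,\qquad |c_j^\alpha-c_j^\beta|\to\infty\quad(\alpha\ne\beta).$$

The function u is constant on $B_4\setminus\overline B_1$. Extend it by that constant, and put φ = φ₀+u.

On a ball V ⋐ Ω ∩ B₄, write w_j = φ₀+u_j−ψ and w = φ−ψ. The phase {w_j = c_j^α+l} converges in measure to A_α ∩ {w = l}. Distinct pairs (α,l) eventually give distinct phases. The limit sets refine the phases of w. Lower semicontinuity of perimeter therefore shows that w is a partition, with

$$\mathcal H(J_\varphi\cap V)\le\liminf_j\mathcal H(\mathrm{set}(T_j)\cap V).$$

Cover almost all of J_φ by disjoint balls of this kind. This gives E(φ) ≤ σ(Γ), so φ minimizes E by (4). Moreover, $J_\varphi\subset\overline B_1$.

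## 4. The multiplicity estimate

Fix the minimizer just constructed. Write

$$J=J_\varphi,\qquad F_k=\{\theta_\varphi=k\},\qquad a_k=\mathcal H(F_k).$$

Every local partition w = φ−ψ is minimal. In particular, J is stationary in Ω.

Cover $\overline B_3\setminus K$ by Whitney balls W = B(y_W,r_W), with centres in that set, such that r_W = δ(y_W)/10 and the balls ⅕W are disjoint. The balls 4W have bounded overlap and are locally finite in Ω. By (K1), at most Cr^{2−n} of the balls W have radius at least r.

By Lemma 3, ℋ(J ∩ 4W) ≤ Cr_W^{n−1}, and w takes at most N₀ values on 2W. Summing over dyadic scales and using (2), we get

$$\mathcal H(J\cap\{\delta<r\})+\int_{\{\delta<r\}}|h|\,dy\le Cr.\tag{5}$$

### 4.1. A bound for each multiplicity

**Proposition 6.** $a_k\le Ck^{-(n-1)/(n-2)}$.

*Proof.* By (2), ψ has oscillation at most C on each W. The essential range of φ on W therefore lies in N₀ intervals of length C. Hence its essential range on B₃ ∩ {δ ≥ r} lies in a finite union of intervals Z with |Z| ≤ C₁r^{2−n}.

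Choose r so that C₁r^{2−n} = k/2. Apply Lemma 5 with G = ℝ∖(Z+kℤ). Since E(φ) = σ(Γ), estimate (5) gives

$$a_k\le\frac2k\int_{\{\delta<r\}}|h|\,dy\le\frac{Cr}{k}\le Ck^{-(n-1)/(n-2)}.\qquad∎$$

This bound alone misses Theorem 4 by a logarithm. To close the gap, we show that few Whitney balls contain junctions.

### 4.2. A square-function estimate

For y ∈ J, set

$$q(y)=\int_K\frac{((y-x)\cdot\nu(y))^2}{|y-x|^{n+1}}\,d\mu(x).$$

**Lemma 7.** $\int_Jq\,d\mathcal H\le C$.

*Proof.* The vector field

$$X(y)=\int_K\frac{y-x}{|y-x|^{n-1}}\,d\mu(x)$$

is smooth in Ω. Its tangential divergence on J is (n−1)q.

For small r, choose a smooth χ_r with values in [0,1], equal to 0 on {δ ≤ r} and to 1 on {δ ≥ 2r}, with |∇χ_r| ≤ C/r. Since J is bounded, we can test stationarity with χ_rX. This gives

$$\int_J\chi_r\,q\,d\mathcal H\le\frac Cr\int_{J_r}|X|\,d\mathcal H,\qquad J_r=J\cap\{r\le\delta\le2r\}.$$

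If y ∈ J_r and z ∈ K ∩ B_{3r}(y), then |X(y)−R_r(z)| ≤ C. Indeed, the region |x−z| ≤ 6r contributes at most C to each integral. Outside that region the kernels differ by at most Cr|x−z|^{1−n}, whose integral is bounded by (K1). Averaging over z yields

$$|X(y)|\le Cr^{2-n}\int_{B_{3r}(y)}(1+|R_r|)\,d\mu.$$

Also, ℋ(J_r ∩ B_{3r}(z)) ≤ Cr^{n−1} by Lemma 3(a). Fubini's theorem and (K2) now give

$$\int_J\chi_r\,q\,d\mathcal H\le C\int_K(1+|R_r|)\,d\mu\le C.$$

Let r → 0. ∎

### 4.3. Counting junctions

Call W *simple* if every point of $\overline W$ has a neighbourhood on which w takes at most two values, up to a null set. Let 𝓑 be the family of Whitney balls that are not simple.

**Lemma 8.** $\sum_{W\in\mathcal B}r_W^{n-2}\le C$.

*Proof.* Let x_W be a point of K nearest to y_W. We claim that there is ε > 0 such that W is simple whenever

$$(x_W,100r_W)\text{ is }\varepsilon\text{-flat}\qquad\text{and}\qquad\int_{J\cap4W}q\,d\mathcal H\le\varepsilon r_W^{n-2}.\tag{6}$$

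The proof is a cone-splitting argument. Suppose there are counterexamples with ε_j → 0, possibly for different sets K with the same constants. Rescale each W to B₁. Along a subsequence, the relabelled partitions w_j converge in B₄ to a minimal partition w_∞. The points x_W converge to a point x_∞, and the approximating planes converge to a plane L through x_∞. Bilateral flatness gives dist(0,L) = 10.

Fix x ∈ L ∩ B₅₀(x_∞). By bilateral flatness and (K1), the rescaled measures μ_j give each fixed neighbourhood of x a mass bounded below for large j. The second condition in (6) therefore provides points x_j → x with

$$\int_{J_{w_j}\cap B_4}((y-x_j)\cdot\nu)^2\,d\mathcal H(y)\to0.$$

By (1), (y−x)·D**1**_P = 0 for every phase P of w_∞. As x varies, the vectors y−x span the directions of the hyperplane through y and L. So w_∞ depends only on the angle around L.

Each angular jump meeting B₂ contributes a fixed positive area in B₃, so there are finitely many. They are disjoint in B₂, because L misses B₄. Thus w_∞ takes at most two values near each point of $\overline B_1$. By Lemma 3(c) and a finite covering, the same holds for w_j when j is large. This contradiction proves the claim.

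By Lemma 7 and bounded overlap, the balls violating the second condition in (6) satisfy Σr_W^{n−2} ≤ C.

Suppose W violates the first condition. Then no pair in

$$(K\cap B_{r_W}(x_W))\times[200r_W,400r_W]$$

is ε/4-flat. These sets have bounded overlap, and each has measure at least cr_W^{n−2} with respect to dμ dr/r. Property (K3) bounds the sum over such W with r_W < 1/400. There are only boundedly many larger balls. ∎

### 4.4. Summing over multiplicities

Put β = (n−2)/(n−1).

**Proposition 9.** $\sum_ka_k^\beta\le C$.

*Proof.* Where w takes only two values, the multiplicity on J is constant. Hence each F_k is separately stationary in the open set

$$O=\Omega\setminus\bigcup_{W\in\mathcal B}\overline W.$$

For W ∈ 𝓑, choose ξ_W ∈ C_c^∞(2W;[0,1]) equal to 1 near $\overline W$, with |∇ξ_W| ≤ C/r_W. Put

$$\zeta=\chi_r\prod_{W\in\mathcal B}(1-\xi_W).$$

This function is smooth and supported in O. By (5) and Lemma 8, $\int_J|\nabla\zeta|\,d\mathcal H\le C$, uniformly in r.

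The set F_k is bounded. The Allard–Michael–Simon inequality for stationary varifolds [18, Theorem 18.6] gives

$$\Big(\int_{F_k}\zeta^{1/\beta}\,d\mathcal H\Big)^\beta\le C\int_{F_k}|\nabla\zeta|\,d\mathcal H.$$

Since t ↦ t^β is subadditive,

$$\mathcal H(F_k\cap\{\delta\ge2r\})^\beta\le C\int_{F_k}|\nabla\zeta|\,d\mathcal H+\sum_{W\in\mathcal B}\mathcal H(F_k\cap2W)^\beta.$$

Now sum over k. The sets F_k are disjoint. Each 2W meets at most N₀² of them in positive area. Therefore

$$\sum_k\mathcal H(F_k\cap\{\delta\ge2r\})^\beta\le C+C\sum_{W\in\mathcal B}r_W^{n-2}\le C.$$

Let r → 0. ∎

**Proof of Theorems 4 and 1.** Proposition 6 gives $k^{1/(n-2)}a_k^{1/(n-1)}\le C$. By Proposition 9,

$$\int_J\theta_\varphi^{1/(n-2)}\,d\mathcal H=\sum_kk^{1/(n-2)}a_k\le C\sum_ka_k^\beta\le C.$$

For n = 3, (3) gives a filling of size σ(Γ) and mass at most C. ∎

## 5. Boundaries with no minimizer

In this section constants depend only on n, unless a subscript indicates otherwise.

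Call an integral (n−2)-cycle Γ in ℝⁿ *A-heavy* if, for some ε > 0, every filling with **S**(T) ≤ σ(Γ)+ε has **M**(T) ≥ A+ε. This property is stable:

$$\text{if }R\text{ is integral and }\mathbf M(R)\le\varepsilon/4,\text{ then }\Gamma+\partial R\text{ is }A\text{-heavy}.\tag{7}$$

Indeed, adding or subtracting R changes size and mass by at most ε/4, so the definition holds with ε/2.

The main step is to construct small heavy cycles.

**Proposition 10.** *For every A and every ball B_r(x), there is an A-heavy cycle γ supported in that ball with **M**(γ) ≤ r^{n−2}. For n = 3, γ can be chosen as the current of one closed Lipschitz curve in the ball, of length at most r.*

The idea is to thread a tube N times through a loop of multiplicity m. Closely spaced boundary wires force any filling to pay for the wall of the tube. An almost minimizing filling must then leave the interior of the tube nearly unobstructed. As a result, it carries total multiplicity about Nm along the rest of the wall.

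### 5.1. Closely spaced wires force a wall

**Lemma 11.** *Let I ⊂ ℝ² be a segment, and let I_η be its open η-neighbourhood. Let p₀,…,p_l be points of I, including its endpoints, with consecutive gaps at most 2⁻¹¹η. Let g be continuous on $\overline{I_\eta}$, with ½ ≤ g ≤ 2. Define*

$$\tau=\inf\Big\{\int_Hg\,d\mathcal H^1:\ H\subset\overline{I_\eta}\text{ is compact, connected, and contains every }p_i\Big\}.$$

*If Y is an integral 1-current whose boundary in I_η is ±Σ⟦p_i⟧, then*

$$\int_{\mathrm{set}(Y)\cap I_\eta}g\,d\mathcal H^1\ge\tau.$$

*Proof.* Decompose Y into arcs and loops without cancellation of mass or boundary mass [15, 4.2.25]. All the p_i have the same sign. So each is joined to ∂I_η by an arc lying, up to a null set, in set(Y) ∩ I_η.

Let H be one of the finitely many components of the union of these arcs. Choose o ∈ H at distance η/2 from I. The disk B_{η/4}(o) lies in I_η and misses I. We modify H in one of two ways.

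- If H has length at least 8η in this disk, replace that part by the boundary circle. The result is connected. The saving in weighted length is at least 4η−πη.
- Otherwise, some circle ∂B_s(o) with η/8 < s < η/4 meets H in at most 64 points. Delete H ∩ B_s(o). At most 64 components remain, and the saving is at least η/16.

After doing this for every H, discard components that contain no p_i. Join the remaining components using segments between consecutive p_i. We need fewer segments than there are components, and each costs at most 2⁻¹⁰η. Since 64·2⁻¹⁰η = η/16, the savings pay for them. The resulting set is admissible for τ. ∎

### 5.2. Proof of Proposition 10

Write points as (x,z) ∈ ℝ^{n−1} × ℝ, and put ρ = |x| and ω = ℋ^{n−2}(S^{n−2}). Fix η > 0 small, depending only on n. The other parameters are positive integers N, m and ℓ, with ℓ large.

**The tube.** Choose a horizontal (n−1)-cube D ⊂ {z < −10}, with vertices in (5,…,5)+10ℤⁿ and side at most CN^{1/(n−1)}. Choose an injective path α along the edges of the lattice 10ℤⁿ such that:

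- α comes in from infinity along a ray;
- α crosses D exactly N times, always upwards;
- α stays in {z ≤ −10} until its last edge, which runs from (0,−10) to the origin.

To arrange this, take N well-separated vertical lattice segments through D and join them in succession by disjoint arcs around D. Place the whole configuration sufficiently far below z = 0. Define

$$V=\big((\alpha+(-2,2)^n)\cap\{z<0\}\big)\ \cup\ \{\rho<1,\ 0\le z<\ell\}.$$

Extend α vertically to (0,ℓ−1). The *core* is the union of the open axis-parallel cubes of side 1/n centred on this extended path.

Choose heights η = z₀ < … < z_l = ℓ−η, with gaps at most 2⁻¹¹η and l ≤ Cℓ. Let D_i = {ρ < 1, z = z_i}. Orient D and all D_i upwards, and set

$$T_1=m[\![D]\!]+\sum_i[\![D_i]\!].$$

The cross-sections made by D and the D_i cut V into successive pieces. Hence there is an integer-valued function v on V, zero on the unbounded end, with Dv = T₁ in V. It satisfies v ≥ Nm on V ∩ {z > 0}. Extend v by zero.

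The current T₁−Dv has the same boundary as T₁. It is carried by

$$P\cup\{\rho=1,\ 0\le z\le\ell\},$$

where P consists of D∖V and finitely many bounded flat pieces of ∂V. The set P is independent of m and ℓ, except that its cap at height ℓ is translated.

Let I = {1} × [η,ℓ−η] in the (ρ,z) half-plane. The *shell* is the set obtained by rotating I_η about the z-axis. It is disjoint from P and from the core. Let τ be the constant in Lemma 11 for p_i = (1,z_i) and g = ρ^{n−2}.

**Wires on the flat pieces.** Choose finitely many disjoint closed (n−1)-cubes in P, covering all but η/2 of its area. Choose them away from ∂D and from the closure of the shell.

In suitable coordinates, such a cube is [0,a]^{n−1} × {0}. Surround it by the box (0,a)^{n−1} × (−η′,η′). For small η′, these boxes are mutually disjoint and miss the core, the shell and ∂D.

Choose points s_i from η′ to a−η′, with gaps at most 2⁻¹¹η′. Orient the cube and give it multiplicity #{i : s_i ≤ x₁}. Let Q be the sum of these currents. These choices can be made independently of m and ℓ, apart from the translation of the cap. In particular, **M**(Q)+**M**(∂Q) ≤ C_N. Define

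$$\gamma=\partial(T_1+Q).$$

**An upper bound for the size.** The current T₁+Q−Dv fills γ. Its part on the rotated segment I is the rotation of a 1-current whose boundary is supported on the p_i. Any compact connected set of finite length containing the p_i carries an integral current with that same boundary. Replacing the profile in this way gives

$$\sigma(\gamma)\le\mathcal H(P)+\omega(\tau+2\eta).\tag{8}$$

**A lower bound outside the core.** Let T be any filling of γ.

In each box, slice T by the coordinates x₂,…,x_{n−1}. Lemma 11 with g = 1, and the coarea formula, show that set(T) has area at least (a−2η′)a^{n−2} in the box. If η′ was chosen small enough, these areas sum to at least ℋ(P)−η.

In the shell, slice by x/|x| ∈ S^{n−2}. This map has (n−2)-Jacobian at most ρ^{2−n}. Lemma 11 with g = ρ^{n−2} shows that set(T) has area at least ωτ in the shell.

Now suppose **S**(T) ≤ σ(γ)+η. Comparing these bounds with (8), we obtain

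$$\mathcal H(\mathrm{set}(T)\cap\mathrm{core})\le(2\omega+2)\eta.\tag{9}$$

This bound is independent of N, m and ℓ.

**A lower bound for the mass.** Write T = T₁+Q−Du, with u ∈ BV(ℝⁿ;ℤ) of compact support. In the core, D(v−u) = T.

If η is small enough, (9) and the relative isoperimetric inequality show that v−u takes a single value on more than 9/10 of each cube of the core. This dominant value is locally constant as the cube slides along the path. It is zero far out on the initial ray, so it is zero for every cube.

Thus u ≥ Nm on more than 9/10 of each cube in the vertical column of length ℓ−1. For 0 < t < Nm, the set {u > t} is bounded. Slicing it by horizontal lines through the column shows that its perimeter is at least cℓ. By the coarea formula,

$$\mathbf M(T)\ge|Du|(\mathbb R^n)-\mathbf M(T_1+Q)\ge cNm\ell-CNm-C\ell-C_N.$$

**Choice of parameters.** Put $m=\lceil\ell^{n-2}N^{-(n-2)/(n-1)}\rceil$, and take ℓ sufficiently large in terms of N. Then diam spt γ ≤ Cℓ and

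$$\mathbf M(\gamma)\le CmN^{(n-2)/(n-1)}+C\ell+C_N\le C\ell^{n-2}.$$

On the other hand, every filling with **S**(T) ≤ σ(γ)+η satisfies

$$\mathbf M(T)\ge cN^{1/(n-1)}\ell^{n-1}.$$

When n = 3, the loops making up γ can be connected by segments of total length at most ℓ+C_N. Traversing each segment in both directions represents γ by one closed curve of length at most Cℓ.

Scale by r/(Cℓ) and translate into B_r(x). The mass lower bound becomes cN^{1/(n−1)}r^{n−1}, which exceeds A+1 for large N. ∎

### 5.3. Adding heavy cycles

**Lemma 12.** *Let Γ be a cycle supported in a compact convex polytope Π, and let p be a vertex of Π. Every ball B_s(p) contains a ball B_{2r}(x), disjoint from Π, with the following property. If γ is A-heavy and supported in B_r(x), then Γ+γ is A-heavy.*

*Proof.* The nearest-point projection π onto Π equals p on the normal cone at p. This cone has nonempty interior. Choose B_{2r}(x) in that interior and in B_s(p), and translate so that x = 0.

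Define a 1-Lipschitz map f by

$$f(y)=y\quad(|y|\le r),\qquad f(y)=(2r-|y|)_+\frac{y}{|y|}\quad(|y|\ge r).$$

If T fills Γ+γ, then π_#T fills Γ and f_#T fills γ. The map π is constant inside B_{2r}, and f is constant outside it. Hence

$$\mathbf S(\pi_\#T)+\mathbf S(f_\#T)\le\mathbf S(T).$$

Also, σ(Γ+γ) ≤ σ(Γ)+σ(γ). So **S**(T) ≤ σ(Γ+γ)+ε implies **S**(f_#T) ≤ σ(γ)+ε. Since **M**(T) ≥ **M**(f_#T), the claim follows. ∎

### 5.4. Proof of Theorem 2

It suffices to construct a cycle that is i-heavy for every positive integer i.

**(b)** First let n = d+1, and start with Γ₀ = 0. Given Γ_i, enclose its support in a cube. Apply Proposition 10 and Lemma 12 in a ball of radius s_i ≤ 2⁻ⁱ about a vertex. This gives an (i+1)-heavy cycle Γ_{i+1} = Γ_i+γ_i. The side of the enclosing cube need only grow by 2s_i.

The sum Γ = Σγ_i converges in mass and has compact support, so it is an integral cycle. Coning each γ_j shows that Γ−Γ_i has a filling of mass at most $\sum_{j\ge i}s_j^{n-1}$. If the s_j decrease fast enough, (7) shows that Γ is i-heavy for every i.

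For n > d+1, use the same cycle in ℝ^{d+1} ⊂ ℝⁿ. Orthogonal projection onto ℝ^{d+1} increases neither size nor mass, so the conclusion persists.

**(a)** Start with a triangle Γ₀. Suppose Γ_i is a polygonal Jordan curve, and p_i is a vertex of its convex hull. Choose a small ball B^i = B_{s_i}(p_i) whose closure meets Γ_i only in two segments issuing from p_i.

Proposition 10 and Lemma 12 give a closed curve γ_i in B^i, of length at most s_i, such that Γ_i+γ_i is (i+1)-heavy. This curve lies outside the convex hull of Γ_i. Attach it at p_i by a segment traversed in both directions.

Approximate the resulting path in B^i by a polygonal path in general position, with the same endpoints and length at most 6s_i. In ℝ³ such a path is injective. The straight-line homotopy between the two paths can be made to have arbitrarily small mass. By (7), we obtain an (i+1)-heavy polygonal Jordan curve Γ_{i+1} that agrees with Γ_i outside B^i.

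For a close enough approximation, Γ_{i+1} leaves the convex hull of Γ_i. Its own convex hull therefore has a vertex p_{i+1} ∈ B^i. We can thus continue with B^{i+1} ⋐ B^i and s_{i+1} ≤ s_i/2.

The modifications take place in nested balls shrinking to a point, and their lengths are summable. The curves therefore converge to a rectifiable Jordan curve Γ, which is locally polygonal away from that point. The cycle Γ−Γ_i lies in $\overline{B^i}$ and has mass at most Cs_i. It therefore has a filling of mass at most Cs_i².

Each s_i is chosen after Γ_i, so it can be taken small enough for (7) to apply. Then Γ is i-heavy for every i. ∎
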